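\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\swapnumbers
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{fact}[subsubsection]{Fact}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{question}[subsubsection]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\bK}{\mathbf K}
\newcommand{\ii}{\mathrm i}
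\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\Pres}{\operatorname{Pres}}
\newcommand{\EI}{\mathrm{EI}}

\title{Elementary equivalence versus isomorphism over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that ZFC does not decide whether elementarily equivalent function fields over $\Q_p$ are isomorphic, and that the same holds for formally real function fields over $\R$. The answer is positive in the constructible universe. If all projective sets have the Baire property, then there are continuum many elementarily equivalent function fields of transcendence degree $10$, no two of which embed into each other.

Without additional axioms, we prove that every transcendental function field of either kind is bi-interpretable with second-order arithmetic, and that it is determined by its theory once the elements of the base field are named.
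\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{Pop}, F.~Pop proved that two elementarily equivalent finitely generated fields embed into each other, and that they are isomorphic if one of them is of general type. He obtained parallel results for function fields over algebraically closed fields, where the case of curves had been studied by J.-L.~Duret \cite{Duret} and D.~Pierce \cite{Pierce}. The question whether the theory of a field determines it within such a class is known as the \emph{elementary equivalence versus isomorphism problem}. For finitely generated fields of characteristic different from $2$, it was answered positively by P.~Dittmann and Pop \cite{DP}.

What is the answer for function fields over $\R$ and $\Q_p$? These base fields have no non-trivial automorphisms, a property whose relevance to the problem is discussed by P.~L.~Clark in \cite{Clark}. There are continuum many function fields over each of them, so the theory of such a field would have to record real or $p$-adic moduli. Several definability results are available. B.~Poonen and Pop \cite{PP} defined the constants and the relation of algebraic dependence, L.~Moret-Bailly \cite{MB} proved diophantine undecidability for real function fields and for $p$-adic ones with $p$ odd, and K.~J.~Becher, N.~Daans and Dittmann \cite{BDD} defined the valuations of function fields of $p$-adic curves. To our knowledge, the problem itself has remained open over both base fields. We show here that it is independent of the usual axioms of set theory.

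\subsection{Summary of main results}

Let $K$ be $\R$ or $\Q_p$. We write $\cF_K$ for the class of finitely generated field extensions of $K$, which we require to be formally real if $K=\R$. Unless otherwise stated, fields are structures in the language of rings, and embeddings are not assumed to be $K$-linear. Two fields are \emph{bi-embeddable} if each embeds into the other. Consider the statement
\[
(\EI_K)\qquad \text{any two elementarily equivalent fields in $\cF_K$ are isomorphic.}
\]
Our main result is the following (see Theorems \ref{thm:WO} and \ref{thm:BP}).

\begin{maintheorem}
Let $K$ be $\R$ or $\Q_p$, where $p$ is any prime.
\begin{enumerate}[(1)]
\item The axiom of constructibility implies $(\EI_K)$.
\item If every projective set has the Baire property, then $\cF_K$ contains $2^{\aleph_0}$ elementarily equivalent fields of transcendence degree $10$ over $K$, no two of which are bi-embeddable.
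\end{enumerate}
In particular, if $\mathrm{ZFC}$ is consistent, it neither proves nor refutes $(\EI_K)$.
\end{maintheorem}

The hypothesis of (2) follows from projective determinacy. Under that axiom, even the analogue of Pop's embedding theorem fails over $\R$ and $\Q_p$.

The Main Theorem is deduced from two theorems of ZFC. The first says that a field in $\cF_K$ can describe its own presentations. Let $\bK$ denote the structure $(K,+,\cdot,\N)$, which is a form of second-order arithmetic.

\begin{theoremA}[Later Theorem \ref{thm:A}]
Every $F\in\cF_K$ which is transcendental over $K$ is bi-interpretable, with parameters, with $\bK$. Two fields in $\cF_K$ which are elementarily equivalent in the language with constants for the elements of $K$ are isomorphic over $K$.
\end{theoremA}

The main point is to define the relation $f=P(x_1,\dots,x_r)$ by one formula, uniformly in a code for the polynomial $P$ and with no bound on its degree. We do this by expressing limits. The required estimates come from anisotropic forms in many variables. Over $p$-adic fields, these are the counterexamples to Artin's conjecture found by G.~I.~Arkhipov and A.~A.~Karatsuba \cite{AK} and Y.~Alemu \cite{Alemu}.

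Without constants for $K$, the theory must single out one presentation among many. A definable well-ordering of the reals makes this possible. The second theorem shows why some such hypothesis is needed.

\begin{theoremB}[Later Theorem \ref{thm:B}]
There are a non-empty perfect Polish space $\Omega$, a countable group $G$ of homeomorphisms of $\Omega$ all of whose orbits are dense, and fields $F_\omega\in\cF_K$ of transcendence degree $10$, for $\omega\in\Omega$, such that:
\begin{enumerate}[(1)]
\item $F_{g\omega}\cong F_\omega$ for all $g\in G$ and $\omega\in\Omega$;
\item for each $\omega$, there are only countably many $\omega'$ such that $F_\omega$ and $F_{\omega'}$ are bi-embeddable;
\item for each sentence $\sigma$, the set $\{\omega: F_\omega\models\sigma\}$ is projective.
\end{enumerate}
\end{theoremB}

The fields $F_\omega$ are attached to elliptic curves, and $G$ acts through isogenies of odd degree. They are built from varieties of the kind that occur in the descent on Ch\^atelet surfaces of J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and P.~Swinnerton-Dyer \cite{CSS}. From that work we take the idea that such a variety is rational as soon as it has a suitable rational point.

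The set-theoretic part of the argument follows a known pattern. M.~Ajtai \cite{Ajtai} used definable well-orderings and generic reals to show that ZFC does not decide whether second-order equivalent countable structures are isomorphic. Set theory also enters the study of rings of holomorphic functions by J.~Becker, C.~W.~Henson and L.~A.~Rubel \cite{BHR}.

\subsection*{Structure of the paper}
Section \ref{sec:def} contains the definability results, Theorem A and the first half of the Main Theorem. In Section \ref{sec:fields} we attach function fields to elliptic curves and compare them. In Section \ref{sec:orbits} we construct the space $\Omega$ and prove Theorem B and the second half of the Main Theorem. Some questions are collected in Section \ref{sec:questions}.

\section{Definability in function fields over local fields}\label{sec:def}

\subsection{Preliminaries and notation}\label{sec:prelim}

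Throughout the paper, $L$ denotes $\R$ if $K=\R$, and a finite Galois extension of $\Q_p$ if $K=\Q_p$. By Krasner's lemma we may write $L=K[T]/(\chi)$ with $\chi\in\Q[T]$ monic. We give $L^n$ the maximum norm $\|\cdot\|$. Formulas have no parameters unless we say otherwise. Recall that the closed unit ball of $L$ is defined by an existential formula. Hence the topology of $L$ is definable, and every field endomorphism of $L$ is continuous and is therefore a $K$-automorphism.

\begin{definition}
Let $F$ be a finitely generated extension of $L$. A \emph{model} of $F$ is a smooth integral $L$-variety with function field $F$. We say $F$ is \emph{pointed} over $L$ if it is transcendental over $L$ and has a model with an $L$-point.
\end{definition}

By the Artin--Lang theorem, every transcendental member of $\cF_\R$ is pointed over $\R$. We will use the following standard consequences of the implicit function theorem.

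\begin{fact}\label{fact:ift}
Let $F$ be pointed over $L$ and let $X$ be any model of $F$. Then $X$ is geometrically integral and $X(L)$ is Zariski dense in $X$. If $U\subseteq X$ is a non-empty Zariski open set, then $U(L)$ is dense in $X(L)$ for the analytic topology. The image of $X(L)$ under a non-constant regular function has non-empty interior.
\end{fact}

\begin{notation}\label{not:codes}
The digits of the binary or $p$-adic expansion of an element of $K$ are definable in $\bK=(K,+,\cdot,\N)$. Thus the definable relations of $\bK$ are those definable in second-order arithmetic, and finite sequences from $K$ may be coded by single elements of $K$. Given $r\geq1$, we fix in this way a surjection $c\mapsto P_c$ from $K$ onto $K[X_1,\dots,X_r]$. Coding finite lists of generators, we also fix a surjection $c\mapsto I_c$ from $K$ onto the set of ideals of this ring. The relations $b=P_c(a)$ and $P_{c'}\in I_c$ are definable in $\bK$.

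In $(L,+,\cdot,\N)$, the subfield $K$ is definable as the closure of $\Q$. So is the relation $b=P_c(a)$ for $c\in K$, $a\in L^r$ and $b\in L$: one writes $a$ and $b$ in the basis given by the powers of any root of $\chi$.
\end{notation}

The following way of defining constants is well known (see \cite{Duret,PP}). Let $\Con_m(z)$ be the existential formula saying that $z=c/c'$ for some $c$ and $c'\neq0$ such that $1+c^{2m}$ and $1+(c')^{2m}$ are squares.

\begin{lemma}\label{lem:const}
If $F$ is pointed over $L$, then $\Con_m$ defines $L$ in $F$ for all sufficiently large $m$.
\end{lemma}

\begin{proof}
For all small $c\in L$ the element $1+c^{2m}$ is a square, so every element of $L$ satisfies $\Con_m$. If $c\in F\setminus L$ and $1+c^{2m}$ is a square, then a smooth projective model $\overline X$ of $F$ dominates the curve $y^2=1+x^{2m}$, which has genus $m-1$. Pulling back differentials gives $m-1\leq\dim H^0(\overline X,\Omega^1)$.
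\end{proof}

\subsection{A certificate for boundedness}

A form over $L$ is \emph{anisotropic} if it has no non-trivial zero in $L$.

\begin{fact}[\cite{AK} for $\Q_p$, \cite{Alemu} in general]\label{fact:AK}
Let $L$ be a finite extension of $\Q_p$. For every $i$ there is an anisotropic form over $L$, of some degree $d$, in more than $d^i$ variables.
\end{fact}

\begin{lemma}\label{lem:form}
For every $r\geq1$ there are $\delta\geq2$ and a form $Q$ of degree $\delta$ in $\delta^r+1$ variables, with rational coefficients, which is anisotropic over $L$.
\end{lemma}

\begin{proof}
For $L=\R$ take a sum of squares. Otherwise let $n=[L:\Q_p]$, and apply Fact \ref{fact:AK} with $i$ such that $2^{i-r}\geq n^r$. Necessarily $d\geq2$, so $d^i\geq(nd)^r$. The product of the Galois conjugates of the form has degree $\delta=nd$, has coefficients in $\Q_p$, and is anisotropic over $L$. Set the superfluous variables equal to zero. Anisotropy is an open condition on the coefficients, by compactness of projective space, so we may make them rational.
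\end{proof}

For $P\in L[X_1,\dots,X_r]$, let $\|P\|_1$ be the sum of the absolute values of the coefficients of $P$. This norm is submultiplicative. What matters in the next proposition is that the system of equations does not depend on the degree of $P$.

\begin{proposition}\label{prop:cert}
Let $r\geq1$. There are a finite system $\Sigma_r(x,f,w)$ of polynomial equations over $\Q$, where $x=(x_1,\dots,x_r)$, and real numbers $\varepsilon,\eta,C_0>0$ such that the following holds.
\begin{enumerate}[(1)]
\item If $(x,f,w)$ is a solution in $L$ and $\|x\|\leq\eta$, then $|f|\leq C_0$.
\item For every $P\in L[X_1,\dots,X_r]$ with $\|P\|_1\leq\varepsilon$, there is a tuple $w$ from $L[X_1,\dots,X_r]$ such that $(X,P,w)$ is a solution.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q$ and $\delta$ be given by Lemma \ref{lem:form}. By compactness there is $\kappa>0$ with $|Q(z)|\geq\kappa\|z\|^\delta$ for all $z$ over $L$. Choose successively $\varepsilon>0$, $c\in\Q^\times$ and $\eta>0$ such that
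\[
\delta\,\|Q\|_1\,\varepsilon^{\delta-1}\leq\tfrac12,\qquad |c|\leq\varepsilon,\qquad \delta\,(\eta/|c|)^{\delta-1}<\kappa .
\]
The tuple $w$ consists of variables $v_j$ and $z_{j,i}$, for $1\leq j\leq r$ and $0\leq i<\delta$, and of variables $y_\nu$ for $\nu\in\{0,\dots,\delta-1\}^r$. The system $\Sigma_r$ is
\begin{align}
Q(cv_j,z_{j,0},\dots,z_{j,\delta-1},0,\dots,0)&=\sum_{i<\delta}(x_jv_j)^i z_{j,i}\qquad(1\leq j\leq r),\label{eq:one}\\
Q\big(f,(y_\nu)_\nu\big)&=\sum_\nu (x_1v_1)^{\nu_1}\cdots(x_rv_r)^{\nu_r}\,y_\nu .\label{eq:two}
\end{align}

For (1), we first show that $|x_jv_j|\leq1$ for each $j$. Suppose not, and set $M=\|(cv_j,z_{j,0},\dots,z_{j,\delta-1})\|$. Then $M>0$ and $1<|x_jv_j|\leq\eta M/|c|$, so \eqref{eq:one} gives
\[
\kappa M^\delta\leq\delta\,|x_jv_j|^{\delta-1}M\leq\delta\,(\eta/|c|)^{\delta-1}M^\delta ,
\]
contrary to the choice of $\eta$. Now set $M=\|(f,(y_\nu)_\nu)\|$. By \eqref{eq:two} we have $\kappa M^\delta\leq\delta^rM$. Thus (1) holds with $C_0=(\delta^r/\kappa)^{1/(\delta-1)}$.

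For (2), let $V_m$ be the space of polynomials of degree less than $m$ in each variable, and choose $m\geq1$ with $P\in V_m$. Give $V_m^{\delta^r}$ the norm $\|y\|_1=\sum_\nu\|y_\nu\|_1$. The linear map
\[
\Theta\colon V_m^{\delta^r}\to V_{\delta m},\qquad (y_\nu)_\nu\mapsto\sum_\nu X_1^{m\nu_1}\cdots X_r^{m\nu_r}y_\nu ,
\]
is a bijective isometry. If $\|y\|_1,\|y'\|_1\leq\varepsilon$, then $Q(P,y)\in V_{\delta m}$ and
\[
\|Q(P,y)\|_1\leq\|Q\|_1\varepsilon^\delta\leq\varepsilon,\qquad
\|Q(P,y)-Q(P,y')\|_1\leq\delta\|Q\|_1\varepsilon^{\delta-1}\|y-y'\|_1\leq\tfrac12\|y-y'\|_1 .
\]
So $y\mapsto\Theta^{-1}(Q(P,y))$ is a contraction of the closed ball of radius $\varepsilon$. Its fixed point solves \eqref{eq:two} with $x_j=X_j$, $v_j=X_j^{m-1}$ and $f=P$. The same argument in the single variable $X_j$, with $cX_j^{m-1}$ in place of $P$, solves \eqref{eq:one} with the same $v_j$.
\end{proof}

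\subsection{Limits, integers and polynomials}

Let $F$ be pointed over $L$. For $x\in F^r$, $f\in F$, $a\in L^r$ and $b\in L$, let $\Lim_r(x,f;a,b)$ be the condition
\[
\forall\lambda\in L\ \ \exists\lambda'\in L\ \ \exists w\ \ \Sigma_r\big(\lambda'(x-a),\,\lambda(f-b),\,w\big),
\]
where $w$ ranges over tuples from $F$. By Lemma \ref{lem:const}, this is a first-order condition. One should read it as ``$f$ tends to $b$ when $x$ tends to $a$''.

\begin{lemma}\label{lem:lim}
The following holds.
\begin{enumerate}[(1)]
\item If $P\in L[X_1,\dots,X_r]$, then $\Lim_r(x,P(x);a,P(a))$ holds for all $x\in F^r$ and $a\in L^r$.
\item Let $X$ be a model of $F$ on which $x$ and $f$ are regular, and let $\xi\in X(L)$. If $\Lim_r(x,f;x(\xi),b)$ holds, then $f(\xi)=b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), fix $\lambda$. When $|\lambda'|$ is large, the polynomial $\lambda(P(a+X/\lambda')-P(a))$ has norm at most $\varepsilon$. Apply Proposition \ref{prop:cert}(2) to it and substitute $X=\lambda'(x-a)$.

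For (2), put $a=x(\xi)$, fix $\lambda$, and choose witnesses $\lambda'$ and $w$. Let $U\subseteq X$ be a non-empty Zariski open set on which $w$ is regular. If $\xi'\in U(L)$ is close enough to $\xi$, then $\|\lambda'(x(\xi')-a)\|\leq\eta$, and so $|\lambda(f(\xi')-b)|\leq C_0$ by Proposition \ref{prop:cert}(1). By Fact \ref{fact:ift} we may let $\xi'$ tend to $\xi$, which gives $|\lambda(f(\xi)-b)|\leq C_0$. Since $\lambda$ was arbitrary, $f(\xi)=b$.
\end{proof}

We now define $\N$ by coding finite sets as sets of zeros, an idea that goes back to R.~M.~Robinson \cite{Rob}.

\begin{proposition}\label{prop:def}
Let $F_1,F_2\in\cF_K$ be transcendental over $K$ and let $r\geq1$. There are formulas, the same for $F_1$ and $F_2$, which define in $F_i$ the sets $\N$ and $K$ and the relation
\[
\{(x,c,f)\in F_i^r\times K\times F_i : f=P_c(x)\}.
\]
\end{proposition}

\begin{proof}
In Steps 1 and 2 we suppose that $F$ is pointed over $L$ and that $\Con_m$ defines $L$ in $F$. The formulas we obtain depend only on $L$, $m$ and $r$.

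\emph{Step 1. The set $\N$.} Consider the definable family of sets
\[
D(t,f,\rho)=\{a\in L: |a|\leq|\rho|\text{ and }\Lim_1(t,f;a,0)\}\qquad(t,f\in F,\ \rho\in L).
\]
We claim that it contains every finite set $S\subseteq L$. Choose $\rho$ with $S\subseteq\{|a|\leq|\rho|\}$, and a non-constant regular function $t$ on a model $X$. By Fact \ref{fact:ift}, after an affine change of $t$ we may assume that $t(X(L))$ contains the ball $\{|a|\leq|\rho|\}$. Put $f=\prod_{s\in S}(t-s)$. The two parts of Lemma \ref{lem:lim} give the two inclusions between $S$ and $D(t,f,\rho)$.

A bounded subset of $L$ is finite if and only if it has no accumulation point in $L$, and this is a first-order condition. Hence the family of all finite subsets of $L$ is definable in $F$. An element $n\in L$ lies in $\N$ if and only if there is a finite $S\subseteq L$ such that $0\in S$ and $a+1\in S$ for all $a\in S\setminus\{n\}$. So $\N$ is definable, and by Notation \ref{not:codes} so is $K$.

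\emph{Step 2. Polynomials.} We claim that $f=P_c(x)$ if and only if
\[
\forall a\in L^r\quad\Lim_r(x,f;a,P_c(a)).
\]
This condition is first-order by Step 1 and Notation \ref{not:codes}. It is necessary by Lemma \ref{lem:lim}(1). If it holds, take a model $X$ on which $x$ and $f$ are regular. By Lemma \ref{lem:lim}(2), the function $f-P_c(x)$ vanishes on the Zariski dense set $X(L)$, so it is zero.

\emph{Step 3. Reduction to pointed fields.} If $K=\R$, both fields are pointed, and it suffices to take $m$ large enough for both. Let $K=\Q_p$. Choose smooth integral $K$-varieties with function fields $F_1$ and $F_2$, and choose $L$ so large that each of their geometric components is defined over $L$ and has an $L$-point. The algebra $F_i\otimes_KL=F_i[T]/(\chi)$ is then a finite product of fields which are pointed over $L$. Its factors are the fields $F_i[T]/(h)$, where $h$ runs through the monic irreducible factors of $\chi$ over $F_i$. Take $m$ large enough for all of them.

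The field $F_i[T]/(h)$, together with the inclusion of $F_i$ in it, is interpreted in $F_i$ uniformly in the coefficients of $h$. The formulas of Steps 1 and 2, evaluated in this field on elements of $F_i$, define the required relations, whichever $h$ is chosen. It remains to quantify existentially over $h$.
\end{proof}

\subsection{Presentations}

We first dispose of the algebraic members of $\cF_K$.

\begin{lemma}\label{lem:alg}
Let $F_1,F_2\in\cF_K$ be elementarily equivalent. If $F_1$ is algebraic over $K$, then $F_1$ and $F_2$ are isomorphic over $K$.
\end{lemma}

\begin{proof}
The field $F_1$ has finitely many square classes, and hence so does $F_2$. If $t\in F_2$ were transcendental over $K$, the infinite group $K(t)^\times/K(t)^{\times2}$ would map to $F_2^\times/F_2^{\times2}$ with finite kernel, since the algebraic closure of $K(t)$ in $F_2$ is finite over $K(t)$. So $F_2$ is algebraic. Each $F_i$ is generated over $K$ by a root of a polynomial in $\Q[T]$ which is irreducible over $K$. This polynomial has a root in the other field, so there are $K$-embeddings in both directions.
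\end{proof}

\begin{definition}
For $F\in\cF_K$, let $\Pres_r(F)$ be the set of $c\in K$ such that $I_c$ is prime and $F$ is isomorphic over $K$ to the fraction field of $K[X_1,\dots,X_r]/I_c$.
\end{definition}

\begin{lemma}\label{lem:pres}
Let $F_1,F_2\in\cF_K$ be transcendental over $K$, and suppose that both can be generated over $K$ by $r$ elements. Then the sets $\Pres_r(F_1)$ and $\Pres_r(F_2)$ are non-empty, and they are defined in $F_1$ and $F_2$ by the same formula.
\end{lemma}

\begin{proof}
Non-emptiness is clear. An element $c\in K$ lies in $\Pres_r(F_i)$ if and only if there is $x\in F_i^r$ such that
\begin{itemize}
\item for all $c'\in K$, we have $P_{c'}(x)=0$ exactly when $P_{c'}\in I_c$;
\item for all $g\in F_i$, there are $c_1,c_2\in K$ with $P_{c_2}(x)\neq0$ and $gP_{c_2}(x)=P_{c_1}(x)$.
\end{itemize}
The result follows from Proposition \ref{prop:def}.
\end{proof}

\begin{theorem}\label{thm:A}
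Every $F\in\cF_K$ which is transcendental over $K$ is bi-interpretable, with parameters, with $\bK$. Two fields in $\cF_K$ which are elementarily equivalent in the language with constants for the elements of $K$ are isomorphic over $K$.
\end{theorem}

\begin{proof}
The structure $\bK$ is definable in $F$ by Proposition \ref{prop:def}. Let $x$ generate $F$ over $K$, with ideal of relations $I_c$. Then $(c_1,c_2)\mapsto P_{c_1}(x)/P_{c_2}(x)$, defined when $P_{c_2}\notin I_c$, is an interpretation of $F$ in $\bK$. This map is definable in $F$ by Proposition \ref{prop:def}. It takes the value $b\in K$ exactly when $P_{c_1}-bP_{c_2}\in I_c$, which is definable in $\bK$. So the two interpretations form a bi-interpretation.

For the second statement, we may assume by Lemma \ref{lem:alg} that both fields $F_1$ and $F_2$ are transcendental. For large $r$, Lemma \ref{lem:pres} gives $\Pres_r(F_1)=\Pres_r(F_2)\neq\emptyset$.
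\end{proof}

\begin{fact}[G\"odel; see {\cite[Chapters 13 and 25]{Jech}}]\label{fact:godel}
The axiom of constructibility is consistent with $\mathrm{ZFC}$ if $\mathrm{ZFC}$ is consistent. It implies that the reals have a well-ordering which is definable without parameters in second-order arithmetic.
\end{fact}

\begin{theorem}\label{thm:WO}
Suppose that the reals have a well-ordering which is definable without parameters in second-order arithmetic. Then $(\EI_K)$ holds.
\end{theorem}

\begin{proof}
Fix a well-ordering of $K$ which is definable in $\bK$. Let $F_1\equiv F_2$ be fields in $\cF_K$. By Lemma \ref{lem:alg}, we may assume that they are transcendental. Let $r$ be as in Lemma \ref{lem:pres} and let $c_i$ be the least element of $\Pres_r(F_i)$. For $q\in\Q$ and $\rho\in\Q^\times$, the inequality $|c_i-q|<|\rho|$ is expressed in $F_i$ by a sentence which does not depend on $i$. Since $\Q$ is dense in $K$, it follows that $c_1=c_2$. So $F_1\cong F_2$.
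\end{proof}

\section{Function fields attached to elliptic curves}\label{sec:fields}

\subsection{The setting}\label{sec:setting}

Let $C$ be the affine curve $Y^2=X^5+1$ over $\Q$, which has genus $2$. Let
\[
k=L(C\times C)=L(s,s',u,u'),\qquad (s')^2=s^5+1,\quad (u')^2=u^5+1,
\]
and put $(u_1,u_2,u_3)=(u,u,1)$. By a \emph{triple} we mean a tuple $e=(e_1,e_2,e_3)$ of distinct elements of $L$. A triple determines the elliptic curve
\[
E_e\colon\ y^2=(x-e_1)(x-e_2)(x-e_3),
\]
whose $j$-invariant we denote by $j(e)$.

\begin{definition}
Let $Y_e\subseteq\mathbb A^7_k$ be given by the equations
\begin{equation}\label{eq:Y}
u_i\,(y_i^2-sz_i^2)=x-e_i\qquad(i=1,2,3).
\end{equation}
We set $F_e=k(Y_e)(t_1,t_2,t_3,t_4)$, where the $t_j$ are indeterminates.
\end{definition}

The coordinate ring of $Y_e$ is obtained from $k[x,z_1,z_2,z_3]$ by adjoining square roots of the polynomials $sz_i^2+(x-e_i)/u_i$. These are irreducible and pairwise non-associate over $\overline k$. So $Y_e$ is geometrically integral of dimension $4$, and $F_e$ is a field of transcendence degree $10$ over $L$.

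Moreover, $F_e$ is pointed over $L$. Indeed, choose an $L$-point of $C\times C$ at which $s$ is a non-zero square and $u\neq0$, and a value of $x$ in $L\setminus\{e_1,e_2,e_3\}$. The equations \eqref{eq:Y} can then be solved in $L$, and the solution is a smooth point because $(y_i,z_i)\neq(0,0)$ for each $i$. In particular, $F_e$ is formally real if $L=\R$. Thus $F_e\in\cF_K$ in all cases.

The following lemma is a version of the rationality statements of \cite{CSS}. We give a direct proof.

\begin{lemma}\label{lem:rational}
Let $M$ be a field containing $k$, and suppose that $Y_e$ has an $M$-point whose $x$-coordinate $x_0$ differs from $e_1,e_2,e_3$. Then $M(Y_e)$ is purely transcendental over $M$.
\end{lemma}

\begin{proof}
Let $A=M[S]/(S^2-s)$, with norm $\Nm$ and trace $\Tr$. Writing $\zeta_i=y_i+z_iS$, the equations of $Y_e$ are $u_i\Nm(\zeta_i)=x-e_i$. Let $(x_0,\pi_1,\pi_2,\pi_3)$ be the given point, and put $c_i=x_0-e_i=u_i\Nm(\pi_i)\neq0$. The invertible substitution $\zeta_i=\pi_i(1+\theta_i)$ turns the equations into
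\begin{equation}\label{eq:theta}
c_i\big(\Tr(\theta_i)+\Nm(\theta_i)\big)=x-x_0\qquad(i=1,2,3).
\end{equation}
Let $w_1,w_2$ be generic elements of $A$, so that their four coordinates generate a purely transcendental extension $M'$ of $M$, and let $w_3=1$. We look for a solution of the form $\theta_i=w_i\mu/\Nm(\mu)$, with $\mu\in A\otimes_MM'$ invertible. The left-hand side of \eqref{eq:theta} is then $c_i(\Tr(w_i\mu)+\Nm(w_i))/\Nm(\mu)$. It is independent of $i$ exactly when
\begin{equation}\label{eq:mu}
\Tr\big((c_iw_i-c_3)\mu\big)=c_3-c_i\Nm(w_i)\qquad(i=1,2).
\end{equation}
This is a system of two linear equations in the two coordinates of $\mu$.

To analyse it, extend scalars to $\overline M$, so that $A$ becomes $\overline M\times\overline M$. Write $w_i=(p_i,q_i)$ and $\mu=(\mu',\mu'')$. The augmented matrix of \eqref{eq:mu} has rows
\[
(\,c_ip_i-c_3,\ \ c_iq_i-c_3,\ \ c_3-c_ip_iq_i\,)\qquad(i=1,2).
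\]
The rows involve disjoint sets of variables, and the ratio of any two entries of a row is non-constant. So all three $2\times2$ minors are non-zero. By Cramer's rule, \eqref{eq:mu} has a unique solution, and $\Nm(\mu)=\mu'\mu''\neq0$.

We have found an $M'$-point of $Y_e$. Its coordinates generate $M'$ over $M$, because $w_i=\theta_i/\theta_3$. Since $Y_e$ is geometrically integral of dimension $4$, this is a generic point over $M$. Hence $M(Y_e)\cong M'$.
\end{proof}

\subsection{From isogenies to isomorphisms}

\begin{definition}
An isogeny $\phi\colon E_e\to E_{e'}$ is \emph{admissible} if it is defined over $L$, has odd degree, and sends $(e_i,0)$ to $(e_i',0)$ for $i=1,2,3$.
\end{definition}

Multiplication by an odd integer fixes the $2$-torsion, so the dual of an admissible isogeny is admissible. The next lemma is the classical compatibility of $2$-descent with such isogenies.

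\begin{lemma}\label{lem:descent}
If there is an admissible isogeny $\phi\colon E_e\to E_{e'}$, then there are $R,g_1,g_2,g_3\in L(X)$, with $R$ non-constant, such that
\[
R(X)-e_i'=(X-e_i)\,g_i(X)^2\qquad(i=1,2,3).
\]
\end{lemma}

\begin{proof}
Write $x\circ\phi=R(x)$, and let $n=\deg\phi$, $T=(e_i,0)$ and $T'=(e_i',0)$. The function $(R(x)-e_i')/(x-e_i)$ has divisor $2D$, where
\[
D=\phi^*(T')-\phi^*(O)-(T)+(O).
\]
The divisor $D$ has degree zero and its points add up to $nT-T=O$. So $D=\operatorname{div}(g)$ for some $g\in L(E_e)$. The origin is not in the support of $D$, and we normalize $g(O)=1$. Since $D$ is invariant under $[-1]$, so is $g$, whence $g\in L(x)$. Now $(R(x)-e_i')/(x-e_i)=cg^2$, where $c$ is the value of $R(x)/x$ at $O$. On both curves, the local parameter $\tau=-x/y$ at $O$ satisfies $x=\tau^{-2}+\cdots$. We have $\tau\circ\phi=\lambda\tau+\cdots$ with $\lambda\in L^\times$. So $c=\lambda^{-2}$, and we take $g_i=g/\lambda$.
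\end{proof}

\begin{proposition}\label{prop:iso}
If there is an admissible isogeny $E_e\to E_{e'}$, then $F_e\cong F_{e'}$.
\end{proposition}

\begin{proof}
Let $(x,(y_i,z_i)_i)$ be the generic point of $Y_e$. By Lemma \ref{lem:descent},
\[
\big(R(x),\,(g_i(x)y_i,\ g_i(x)z_i)_i\big)
\]
is a point of $Y_{e'}$ over $k(Y_e)$, and $R(x)\notin\{e_1',e_2',e_3'\}$. By Lemma \ref{lem:rational}, the field $k(Y_e\times Y_{e'})$ is purely transcendental of degree $4$ over $k(Y_e)$. So it is isomorphic to $F_e$. Using the dual isogeny, we see that it is also isomorphic to $F_{e'}$.
\end{proof}

\subsection{From embeddings to isogenies}

Put $k_0=L(u,u')$, and let $T_e\subseteq\mathbb P^3_{k_0}$ be given by
\[
u_1y_1^2+e_1y_0^2=u_2y_2^2+e_2y_0^2=u_3y_3^2+e_3y_0^2 .
\]
Since the $e_i$ are distinct, this is a smooth intersection of two quadrics, and so a curve of genus one. Its affine part $y_0=1$ is the curve $u_iy_i^2=x-e_i$ $(i=1,2,3)$. It has a non-constant map to $E_e$, given by $(x,\,uy_1y_2y_3)$.

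\begin{lemma}\label{lem:pointless}
The curve $T_e$ has no $k_0$-point.
\end{lemma}

\begin{proof}
Use the discrete valuation of $k_0$ at the point $(u,u')=(0,1)$. It is trivial on $L$ and has uniformizer $u$. Suppose that $(y_0:y_1:y_2:y_3)$ is a $k_0$-point with integral coordinates, not all divisible by $u$. We have
\[
u(y_1^2-y_2^2)=(e_2-e_1)y_0^2,\qquad uy_1^2=y_3^2+(e_3-e_1)y_0^2 .
\]
The first equation shows that $u$ divides $y_0$. The second then shows that $u$ divides $y_3$ and $y_1$. Returning to the first, $u$ divides $y_2$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:kemb}
If $F_e$ embeds into $F_{e'}$ over $k$, then $E_e$ and $E_{e'}$ are isogenous over $\overline{k_0}$.
\end{lemma}

\begin{proof}
\emph{Step 1. A valuation on $F_{e'}$.} Let $\OO\subseteq k=k_0(C)$ be the local ring of the point $(s,s')=(0,1)$. It is a discrete valuation ring with uniformizer $s$ and residue field $k_0$. Let $B$ be the $\OO$-algebra with generators $x,y_i,z_i,t_j$ and relations \eqref{eq:Y} for the triple $e'$. It is free over $\OO[x,z,t]$, so it is a domain with fraction field $F_{e'}$. The quotient $B/sB$ is the polynomial ring in $z,t$ over the coordinate ring of the affine part of $T_{e'}$, and is also a domain. Thus $B_{(s)}$ is a discrete valuation ring of $F_{e'}$, with uniformizer $s$ and residue field $k_0(T_{e'})(z,t)$.

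\emph{Step 2. Reduction of a point.} The embedding gives a point of $Y_e$ over $F_{e'}$. Write it as $(x,\zeta_1,\zeta_2,\zeta_3)$ with $\zeta_i\in F_{e'}(\sqrt s)$, as in the proof of Lemma \ref{lem:rational}, and put $\zeta_0=1$. Then
\[
u_i\Nm(\zeta_i)+e_i\Nm(\zeta_0)
\]
does not depend on $i\in\{1,2,3\}$. This remains true if we multiply $\zeta_0,\dots,\zeta_3$ by a common factor. The extension $F_{e'}(\sqrt s)/F_{e'}$ is totally ramified at the valuation of Step 1. Choose the factor so that all $\zeta_i$ are integral and one is a unit. The residue of $\Nm(\zeta_i)$ is the square of the residue of $\zeta_i$. So the residues of $\zeta_0,\dots,\zeta_3$ form a point of $T_e$ over $k_0(T_{e'})(z,t)$.

Specializing $z$ and $t$, we obtain a point of $T_e$ over $k_0(T_{e'})$, that is, a $k_0$-morphism $T_{e'}\to T_e$. It is non-constant by Lemma \ref{lem:pointless}. Thus the genus one curve $T_{e'}$ dominates both $E_e$ and $E_{e'}$, and these are isogenous over $\overline{k_0}$.
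\end{proof}

\begin{proposition}\label{prop:countable}
Fix a triple $e$. As $e'$ runs through the triples such that $F_{e'}$ and $F_e$ are bi-embeddable, $j(e')$ takes only countably many values.
\end{proposition}

\begin{proof}
Let $H$ be the monoid of embeddings $k\to k$ which map $L$ into $L$. An element of $H$ restricts to a $K$-automorphism of $L$. It is determined by this restriction and by the images of $(s,s')$ and $(u,u')$, which lie in $C(k)\setminus C(L)$. This last set is finite by the theorem of de Franchis: every non-constant rational map $C\times C\dashrightarrow C$ factors through a projection, and $C$ has finitely many non-constant rational self-maps. So $H$ is a finite monoid of injective maps, and therefore a finite group.

We claim that every embedding $\Phi\colon F_{e'}\to F_e$, for any triples $e$ and $e'$, restricts to an element of $H$. By Lemma \ref{lem:const}, one existential formula defines $L$ in both fields, so $\Phi(L)\subseteq L$. By Lemma \ref{lem:rational}, the field $\overline k(Y_e)(t)$ is purely transcendental over $\overline k$. Since $C$ has positive genus and $k$ is algebraically closed in $F_e$, we get $C(F_e)=C(k)$. So $\Phi$ maps $s,s',u,u'$ into $k$, which proves the claim.

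For each $e'$ as in the statement, choose embeddings $\Phi_{e'}\colon F_{e'}\to F_e$ and $\Psi_{e'}\colon F_e\to F_{e'}$. Replacing $\Psi_{e'}$ by $\Psi_{e'}(\Phi_{e'}\Psi_{e'})^{|H|-1}$, we may assume that their restrictions to $k$ are inverse to each other. If $\Phi_{e'}$ and $\Phi_{e''}$ agree on $k$, then $\Psi_{e''}\Phi_{e'}$ embeds $F_{e'}$ into $F_{e''}$ over $k$. By Lemma \ref{lem:kemb}, the curves $E_{e'}$ therefore fall into at most $|H|$ isogeny classes over $\overline{k_0}$. Each such class has countably many $j$-invariants.
\end{proof}

\section{Dense orbits and a zero-one law}\label{sec:orbits}

\subsection{Dense orbits of admissible isogenies}

From now on, $\ii$ denotes a square root of $-1$, and we take $L=\R$ if $K=\R$ and $L=\Q_p(\ii)$ if $K=\Q_p$.

\begin{proposition}\label{prop:orbits}
There are a non-empty perfect Polish space $\Omega$, a countable group $G$ of homeomorphisms of $\Omega$ all of whose orbits are dense, and a continuous map $\omega\mapsto e(\omega)$ from $\Omega$ to the set of triples, such that:
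\begin{enumerate}[(1)]
\item the map $\omega\mapsto j(e(\omega))$ has finite fibres;
\item for all $g\in G$ and $\omega\in\Omega$, there is an admissible isogeny $E_{e(\omega)}\to E_{e(g\omega)}$.
\end{enumerate}
\end{proposition}

Admissible isogenies are closed under composition and duality, so it is enough to check (2) on generators of $G$.

\begin{proof}[Proof for $K=\R$]
Let $\Omega=\R_{>0}$, and let $G$ be the group generated by the odd positive integers, acting by multiplication. For $\omega\in\Omega$, let $\wp$ be the Weierstrass function of the lattice $\Lambda_\omega=\Z+\ii\omega\Z$, and set
\[
e(\omega)=\big(\wp(1/2),\ \wp(\ii\omega/2),\ \wp((1+\ii\omega)/2)\big).
\]
These are distinct real numbers depending continuously on $\omega$. The map $(\wp,\wp'/2)$ identifies $\mathbb C/\Lambda_\omega$ with $E_{e(\omega)}(\mathbb C)$, compatibly with complex conjugation. The $j$-invariant determines $\omega$ up to inversion, which gives (1). For $n$ odd, the inclusion $\Lambda_{n\omega}\subseteq\Lambda_\omega$ induces an isogeny of degree $n$. It commutes with conjugation and respects the three half-periods, so it is admissible.
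\end{proof}

\begin{proof}[Proof for $K=\Q_p$]
Put $e(a)=(0,1,a)$ and write $E_a$ for $E_{e(a)}$. The curve $E_{-1}\colon y^2=x^3-x$ has endomorphism ring $\Z[\ii]$, and all its endomorphisms are defined over $L$. Every $\alpha\in1+2\Z[\ii]$ is an admissible isogeny of $E_{-1}$ to itself.

\emph{Step 1. Deforming $\alpha$.} Let $\mathcal A$ be the ring of power series in $a+1$ over $L$ with positive radius of convergence. It is a henselian local ring with residue field $L$. For $\gamma\in\mathcal A$ with $\gamma(-1)=-1$, let $\cE_\gamma$ be the elliptic curve $y^2=x(x-1)(x-\gamma)$ over $\mathcal A$, and let $\cE=\cE_a$.

The torsion subgroup schemes of $\cE$ are finite \'etale over $\mathcal A$. Hence, for $\alpha\in1+2\Z[\ii]$, the group $\ker\alpha$ lifts uniquely to a finite \'etale subgroup scheme $H_\alpha$ of $\cE$. The special fibre of $\cE/H_\alpha$ is identified by $\alpha$ with $E_{-1}$. So $\cE/H_\alpha$ has an equation
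\[
y^2=(x-f_1)(x-f_2)(x-f_3),
\]
where $(f_1,f_2,f_3)$ reduces to $(0,1,-1)$ and the points $(f_i,0)$ are the images of the three labelled $2$-torsion sections of $\cE$. Set $\gamma_\alpha=(f_3-f_1)/(f_2-f_1)$. This element depends only on the quotient curve with its labelled $2$-torsion. By Hensel's lemma, $f_2-f_1$ has a square root with residue $1$. After a change of variables we thus obtain an isogeny
\[
\phi_\alpha\colon\cE\to\cE_{\gamma_\alpha}
\]
which lifts $\alpha$ and preserves the labelled $2$-torsion.

Composing $\phi_\beta$ with the pullback of $\phi_\alpha$ along $\gamma_\beta$ gives a lift of $\alpha\beta$. By uniqueness of $H_{\alpha\beta}$, we get $\gamma_{\alpha\beta}=\gamma_\alpha\circ\gamma_\beta$. Likewise $\gamma_n=\mathrm{id}$ for every odd integer $n$. In particular, $\gamma_\alpha$ is an invertible germ with inverse $\gamma_{\overline\alpha}$.

\emph{Step 2. A germ of infinite order with unit derivative.} Let $\ell(\alpha)\in\Z$ be the valuation of the derivative $\gamma_\alpha'(-1)\in L^\times$. Then $\ell(\alpha\beta)=\ell(\alpha)+\ell(\beta)$ and $\ell(\overline\alpha)=-\ell(\alpha)$. Choose $\alpha_1\in\{1\pm2\ii\}$ and $\alpha_2\in\{3\pm2\ii\}$ with $\ell(\alpha_1)\geq0\geq\ell(\alpha_2)$. There are $m,n\in\N$, not both zero, such that $\alpha=\alpha_1^m\alpha_2^n$ satisfies $\ell(\alpha)=0$. Put $\gamma=\gamma_\alpha$.

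Suppose that the iterate $\gamma^N$ is the identity for some $N\geq1$. Then $\phi_{\alpha^N}$ is an endomorphism of $\cE$. As $\cE$ has non-constant $j$-invariant, this endomorphism is an integer. So $\alpha^N\in\Z$, which contradicts unique factorization in $\Z[\ii]$. Thus $\gamma$ has infinite order.

\emph{Step 3. The space $\Omega$.} Let $D\subseteq L\setminus\{0,1\}$ be a sufficiently small closed ball around $-1$. Since $|\gamma'(-1)|=1$, the series $\gamma$ converges on $D$ and defines an isometry of $D$ onto itself, and its iterates are also power series converging on $D$. The isogeny $\phi_\alpha$ is given by finitely many elements of $\mathcal A$. So, for $D$ small, it specializes at every $a\in D$ to an admissible isogeny $E_a\to E_{\gamma(a)}$.

By Step 2 and Strassmann's theorem, each $\gamma^N$ with $N\geq1$ has finitely many fixed points in $D$. Hence some $a_0\in D$ has an infinite orbit under the group $G$ generated by $\gamma$. Let $\Omega$ be the closure of this orbit, an infinite compact set. If $a\in\Omega$ is close to $\gamma^N(a_0)$, then $\gamma^{-N}(a)$ is equally close to $a_0$. It follows that every orbit in $\Omega$ is dense. If $\Omega$ had an isolated point, this point would lie in every orbit, so $\Omega$ would be discrete and hence finite. Thus $\Omega$ is perfect. Finally, $a\mapsto j(e(a))$ is at most six-to-one.
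\end{proof}

\subsection{Elementarily equivalent fields}

\begin{theorem}\label{thm:B}
Let $\Omega$, $G$ and $e$ be as in Proposition \ref{prop:orbits}, and put $F_\omega=F_{e(\omega)}$. These fields lie in $\cF_K$ and have transcendence degree $10$, and the following holds:
\begin{enumerate}[(1)]
\item $F_{g\omega}\cong F_\omega$ for all $g\in G$ and $\omega\in\Omega$;
\item for each $\omega$, there are only countably many $\omega'$ such that $F_\omega$ and $F_{\omega'}$ are bi-embeddable;
\item for each sentence $\sigma$, the set $\Omega_\sigma=\{\omega: F_\omega\models\sigma\}$ is projective.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion was checked in Section \ref{sec:setting}. Parts (1) and (2) follow from Proposition \ref{prop:orbits} together with Propositions \ref{prop:iso} and \ref{prop:countable}, respectively.

For (3), write $F_e$ as the fraction field of a domain $L[Z]/J_e$, where $J_e$ is generated by the equations of $C\times C$, the equations \eqref{eq:Y}, and an equation inverting $u$. These generators depend polynomially on $e$. View $L[Z]$ as a standard Borel space. The relation $P\in J_e$ is analytic in $(P,e)$. Represent the elements of $F_e$ by pairs of polynomials whose second entry is not in $J_e$. Then the set of such pairs, equality, addition and multiplication are projective, uniformly in $e$. By induction on formulas, $\{e:F_e\models\sigma\}$ is projective. So is its continuous preimage $\Omega_\sigma$.
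\end{proof}

\begin{fact}\label{fact:BP}
Let $\mathrm{(BP)}$ be the statement that every projective subset of a Polish space has the Baire property.
\begin{enumerate}[(1)]
\item \textup{(Shelah \cite{Shelah})} If $\mathrm{ZFC}$ is consistent, then so is $\mathrm{ZFC}+\mathrm{(BP)}$.
\item \textup{(\cite[Theorem 38.17]{Kechris})} Projective determinacy implies $\mathrm{(BP)}$.
\item \textup{(\cite[Theorem 8.46]{Kechris})} If a group of homeomorphisms of a Polish space has a dense orbit, then every invariant set with the Baire property is meagre or comeagre.
\end{enumerate}
\end{fact}

\begin{theorem}\label{thm:BP}
Assume $\mathrm{(BP)}$. Then $\cF_K$ contains $2^{\aleph_0}$ elementarily equivalent fields of transcendence degree $10$ over $K$, no two of which are bi-embeddable.
\end{theorem}

\begin{proof}
For each sentence $\sigma$, the set $\Omega_\sigma$ is $G$-invariant and projective by Theorem \ref{thm:B}. By Fact \ref{fact:BP}(3), one of $\Omega_\sigma$ and $\Omega_{\neg\sigma}$ is comeagre. There are countably many sentences, so the theory of $F_\omega$ is constant on a comeagre set. Since $\Omega$ is perfect, this set has cardinality $2^{\aleph_0}$. By Theorem \ref{thm:B}(2), it meets $2^{\aleph_0}$ bi-embeddability classes.
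\end{proof}

The Main Theorem follows from Theorems \ref{thm:WO} and \ref{thm:BP}, together with Facts \ref{fact:godel} and \ref{fact:BP}(1).

\section{Concluding remarks and open questions}\label{sec:questions}

\subsection{Fields with a definable presentation}

\begin{remark}
The well-ordering in Theorem \ref{thm:WO} serves only to select a presentation. Suppose that $F\in\cF_K$ has a presentation over $K$ with rational coefficients. Then, for all large $r$, the set $\Pres_r(F)$ contains an element which is definable in $\bK$. By Lemmas \ref{lem:alg} and \ref{lem:pres}, it is a theorem of ZFC that every field in $\cF_K$ which is elementarily equivalent to $F$ is isomorphic to $F$.
\end{remark}

\subsection{Some open questions}

We have not tried to minimize the transcendence degree in Theorem \ref{thm:BP}.

\begin{question}
What is the least $n$ such that ZFC does not prove $(\EI_K)$ for fields of transcendence degree $n$?
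\end{question}

Over $\R$, the arguments of Section \ref{sec:def} need real points, and so they do not apply to function fields in which $-1$ is a sum of squares.

\begin{question}
Does Theorem \ref{thm:A} hold for function fields of geometrically integral real varieties without smooth real points?
\end{question}

\end{document}
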